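\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Pp{\mathbb P}
\newcommand\ab{{\mathrm{ab}}}
\newcommand\pr{\mathrm{pr}}
\newcommand\gen[1]{\langle #1\rangle}

\title{Siegel's Theorem for Modular Curves\\ over the Maximal Abelian Extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A curve of positive genus with at least three cyclotomic cusps has only finitely many integral points over $\Q^\ab$, and they can be found effectively, unless all the cusps are real in a suitable sense. This applies to $X(N)$ for $N\geqslant6$ and to $X_1(N)$ for almost all~$N$. We also bound uniformly, up to a bounded number of prime factors, the torsion over $\Q^\ab$ of elliptic curves with $S$-integral $j$-invariant.
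\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $X$ be a smooth projective curve over $\bar\Q$ and $j$ a non-constant rational function on it. We call the poles of $j$ the \emph{cusps}, and we call a point $P$ \emph{integral} if $j(P)$ is an algebraic integer. By Siegel's theorem, each number field carries only finitely many integral points as soon as $X$ has positive genus or three cusps.

For modular curves with three cusps this was made effective by Bilu~\cite{Bi}. Bilu and Illengo~\cite{BI} used this ``three cusps criterion'' to treat all but finitely many modular curves. In December 2026, proofs of an effective form of Vojta's conjecture for points of bounded degree were announced by Alp\"oge and by OpenAI (see the accounts in~\cite{Me,Tu}); this would dispose of the remaining curves. We make no use of these announcements.

All these statements concern points of bounded degree. The natural field of definition of the modular curves and their cusps, however, is the maximal abelian extension $\Q^\ab$, and one may ask:
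\begin{quote}
\textsl{does Siegel's theorem hold over $\Q^\ab$, that is, over all cyclotomic fields at once?}
\end{quote}
Little seems to be known. Dvornicich and Zannier~\cite{DZ} treated the cyclotomic points at which a given function is a root of unity. Kato's work~\cite{Ka} gives finiteness for modular curves of genus at least~$2$ over a tower $\Q(\mu_{m^\infty})$, in which only finitely many primes ramify. On the other hand, Siksek and Visser~\cite{SV} showed that the $S$-unit equation can have infinitely many solutions in such a tower.

Some hypothesis is certainly needed. Let $F_1,F_2\in\Z[t]$ be monic of positive even degree, with $F_1F_2$ separable. The curve $y_1^2=F_1(t)$, $y_2^2=F_2(t)$, with $j=t$, has positive genus and four cusps, and every $t\in\Z$ gives an integral point over $\Q^\ab$. In this example all the cusps are real. We show that this is the only obstacle.

Call the couple $(X,j)$ \emph{real} if there exist a non-constant map $\pi\colon X(\C)\to X'$ of compact Riemann surfaces, totally ramified at every cusp, and an anti-holomorphic involution $\iota$ of $X'$ fixing the images of all the cusps. (The map $\pi$ may be an isomorphism.)

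\begin{theo}\label{T.cusps}
Let $X$ be of positive genus, with at least three cusps. Assume that $X$, $j$ and each cusp are defined over $\Q^\ab$.
\begin{enumerate}
\item If $(X,j)$ is not real, then $X(\Q^\ab)$ contains only finitely many integral points, and they can be effectively determined.
\item If $(X,j)$ is real, then $\pi$ and $\iota$ can be chosen so that $\iota$ fixes $\pi(P)$ for all but finitely many integral $P\in X(\Q^\ab)$.
\end{enumerate}
\end{theo}

The curve need not be modular, and no units on it are required. Positive genus is needed: the couple $\bigl(\Pp^1,\,t+1/(t^5-t)\bigr)$ is not real, and every root of unity $t$ for which $t^4-1$ is a unit gives an integral point. Nor can $\Q^\ab$ be replaced by the maximal abelian extension of an imaginary quadratic field, over which every modular curve has infinitely many CM points.

For modular curves we take for $j$ the modular invariant.

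\begin{theo}\label{T.modular}
Each of the following curves has only finitely many integral points over $\Q^\ab$, and they can be effectively determined:
\begin{itemize}
\item $X(N)$, for $N\geqslant 6$;
\item $X_1(N)$, for $N\geqslant15$ neither a prime nor twice a prime;
\item $X_0(N)$, for $N\ne 9,16,18,25$ divisible by a square greater than~$4$.
\end{itemize}
\end{theo}

Our other results are uniform in the level. Ribet~\cite{Ri} proved that an elliptic curve has finite torsion over any finite extension of $\Q^\ab$. For curves defined over $\Q$, the abelian division fields were classified by Gonz\'alez-Jim\'enez and Lozano-Robledo~\cite{GL}, and the torsion over $\Q^\ab$ by Chou~\cite{Ch}. The general bounds, such as the bound $O(D\log D)$ of Hindry and Silverman~\cite{HS} for integral $j$-invariant over a field of degree~$D$, grow with the degree. In the next two theorems the degree of $j(E)$ is unrestricted.

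\begin{theo}\label{T.torsion}
Let $K$ be a totally real number field, $S$ a finite set of its places containing the infinite ones, and $d\geqslant1$. There is an effective constant $C=C(K,S,d)$ with the following property. Let $L$ be an extension of $K^\ab$ of degree~$d$, and $E$ an elliptic curve over $L$ with $S$-integral $j$-invariant. Then $E(L)_{\mathrm{tors}}$ is the product of a group of order at most $C$ and of at most $|S|+\log_2d$ cyclic groups of distinct prime orders.
\end{theo}

In particular, for each prime $\ell$ the $\ell$-primary torsion is uniformly bounded. The curve $X(N)$ has no $S$-integral point over any such $L$ when $N>C$, and the same holds for $X_1(N)$ outside a set of levels of density zero.

\begin{theo}\label{T.nonreal}
There is an effective absolute constant bounding the order of $E(\Q^\ab)_{\mathrm{tors}}$ for all elliptic curves $E$ over $\Q^\ab$ whose $j$-invariant is a non-real algebraic integer.
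\end{theo}

We do not settle the real case. For instance, we cannot decide whether $X_1(p)$, for large prime $p$, has finitely many integral points over the maximal real subfield of $\Q^\ab$. Also, Theorems~\ref{T.cusps} and~\ref{T.modular} are proved for integral points only, not for $S$-integral ones.

\subsection{Notation and Conventions}
We view $\bar\Q$ as a subfield of $\C$. The \emph{house} of an algebraic number is the largest absolute value of its conjugates. We write $\bar X$ for the complex conjugate of the curve $X$. A point $P$ and a function $f$ on $X$ have conjugates $\bar P$ and $\bar f$ on $\bar X$, with $\bar f(\bar P)=\overline{f(P)}$. A \emph{unit} on $X$ is a function whose zeros and poles are cusps.

\subsection{Plan of the Article}
In Section~\ref{S.cusps} we prove Theorem~\ref{T.cusps} by applying Runge's method to the point $(P,\bar P)$ of the surface $X\times\bar X$. (For Runge's method in higher dimension, see Levin~\cite{Le}.) Theorem~\ref{T.modular} is deduced in Section~\ref{S.modular}. In Section~\ref{S.relations} we show that multiplicative relations between cross-ratios of torsion points come from isogenies. In Section~\ref{S.torsion} we apply this to the conjugates of one elliptic curve and obtain Theorems~\ref{T.torsion} and~\ref{T.nonreal}.

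\section{The ``Three Cusps Criterion'' over $\Q^\ab$}\label{S.cusps}

\subsection{Lemmas}
We need two classical results. By Loxton's theorem~\cite{Lo}, a cyclotomic integer of house at most $R$ is a sum of at most $M(R)$ roots of unity, with $M(R)$ effective. By the torsion points theorem~\cite{La}, the torsion points of a closed subvariety $V\subset\mathbb G_m^n$ defined over $\bar\Q$ lie on finitely many torsion translates of subtori contained in~$V$, and these can be computed~\cite{AS}. The idea of combining the two, as in the next lemma, is due to Dvornicich and Zannier~\cite{DZ}.

\begin{lemm}\label{L.house}
Let $Y\subset\Pp^r$ be an irreducible curve over $\bar\Q$ of positive geometric genus, and let $R>0$. Only finitely many points of $Y$ have a coordinate vector consisting of cyclotomic integers of house at most $R$. A finite set containing them can be computed.
\end{lemm}

\begin{proof}
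By Loxton's theorem such a vector is $\Lambda(\zeta)$, where $\Lambda\colon\mathbb G_m^n\to\mathbb A^{r+1}$ is one of finitely many linear maps and $\zeta$ is a torsion point. Apply the torsion points theorem to the inverse image under $\Lambda$ of the affine cone over~$Y$. On each of the resulting translates, $\Lambda$ either vanishes identically or defines a rational map to~$Y$. This map is constant, because a torus is a rational variety.
\end{proof}

Let $c_1,\dots,c_k$ be the cusps, with $k\geqslant3$. Let $Z$ be a smooth projective curve with non-constant maps $\pi_1\colon Z\to X$ and $\pi_2\colon Z\to\bar X$. We call $Z$ \emph{balanced} if the divisors $\pi_1^*c_i$ and $\pi_2^*\bar c_i$ are equal for every~$i$.

\begin{lemm}\label{L.real}
If a balanced curve exists, then $(X,j)$ is real. One can choose $\pi$ and $\iota$ so that $\iota$ fixes $\pi(P)$ whenever $(P,\bar P)$ lies on the image of a balanced curve.
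\end{lemm}

\begin{proof}
For $2\leqslant i\leqslant k$ there is a unique meromorphic differential $\eta_i$ on $X(\C)$ which has purely imaginary periods and whose only poles are simple poles at $c_i$ and $c_1$, with residues $1$ and~$-1$. Define a derivation by $\partial h=dh/\eta_2$. Let $F$ be the field generated over $\C$ by the functions
$$
f_{i,n}=\partial^n(\eta_i/\eta_2)\qquad(2\leqslant i\leqslant k,\ n\geqslant0).
$$
Since $f_{3,0}$ is not constant, $F$ is the function field of a curve $X'$, and we obtain a map $\pi\colon X\to X'$. We have $\eta_i=\pi^*\eta_i'$, where $\eta'_i=f_{i,0}\,df_{3,0}/f_{3,1}$. Every point above a pole of $\eta_i'$ is a pole of $\eta_i$, with residue of the same sign. As $\eta_i$ has exactly one pole of each sign, $\pi$ is totally ramified at every cusp.

Let $Z$ be balanced. The differentials $\pi_1^*\eta_i$ and $\pi_2^*\bar\eta_i$ have simple poles, equal residues and imaginary periods, so they coincide. Hence $\pi_1^*f_{i,n}=\pi_2^*\bar f_{i,n}$. The rule
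\begin{equation}\label{E.star}
\pi_1^*h=\pi_2^*\,\overline{h^\iota}
\end{equation}
therefore defines a conjugate-linear automorphism $h\mapsto h^\iota$ of $F$ fixing all the $f_{i,n}$. This description shows that it is an involution and does not depend on~$Z$. It comes from an anti-holomorphic involution $\iota$ of $X'$, with $h^\iota(x)=\overline{h(\iota x)}$. The differential $\eta_i'$ is invariant, and its two poles have distinct real residues, so $\iota$ fixes both. Thus $(X,j)$ is real.

Finally, evaluating~\eqref{E.star} at a point above $(P,\bar P)$ gives $h(\pi(P))=h(\iota\pi(P))$ for all $h\in F$.
\end{proof}

\subsection{Proof of Theorem~\ref{T.cusps}}
Let $U$ be the complement of the cusps in $X$, and let $g$ be the genus. We use two remarks. First, $U\times\bar U$ is finite over the $(j,\bar j)$-plane. Hence a regular function on it, or on a variety finite over it, has a computable bounded denominator at the points where $j$ and $\bar j$ are integral. Second, complex conjugation is central in $\mathrm{Gal}(\Q^\ab/\Q)$, so that
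\begin{equation}\label{E.central}
(P,\bar P)^\sigma=\bigl(P^\sigma,\overline{P^\sigma}\bigr)
\qquad\text{for } P\in X(\Q^\ab),\ \sigma\in\mathrm{Gal}(\bar\Q/\Q).
\end{equation}

\paragraph{Step 1: reduction to a curve.}
Let $y_0=1,y_1,\dots,y_r$ generate the algebra $\Q^\ab[U]$, and let $b$ bound the orders of their poles. Choose local parameters $t_i$ at $c_i$, defined over $\Q^\ab$. Let $\mathcal L_n\subset\Q^\ab[U]$ be the space of functions with poles of order at most~$n$. An element of $\mathcal L_n\otimes\bar{\mathcal L}_n$ has at $(c_i,\bar c_i)$ an expansion in the monomials $t_i^\alpha\bar t_i^{\,\beta}$ with $\alpha,\beta\geqslant-n$. We require, for each~$i$, that all the terms with $\alpha+\beta<b$ vanish. Since $k\geqslant3$, for large $n$ we have
$$
(nk+1-g)^2>k\,\frac{(2n+b)(2n+b+1)}2 .
$$
Thus the dimension exceeds the number of conditions, and there is a solution $f\ne0$.

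The expansions of the functions $f_l=y_lf$ contain only terms with $\alpha+\beta\geqslant0$. At a point $(P,\bar P)$ we have $|t_i|=|\bar t_i|$. Hence $P\mapsto f_l(P,\bar P)$ is bounded near each cusp, and so on all of $U(\C)$. The same holds for each of the finitely many Galois conjugates of our data. The bounds are computable, being suprema of semi-algebraic functions.

By~\eqref{E.central}, the numbers $f_l(P,\bar P)$ have bounded house for $P\in U(\Q^\ab)$. For integral $P$ they also have a bounded common denominator. If $f(P,\bar P)\ne0$, they are projective coordinates of the point $(1:y_1(P):\dots:y_r(P))$. By Lemma~\ref{L.house}, all integral $P\in X(\Q^\ab)$ outside a computable finite set satisfy $f(P,\bar P)=0$.

\paragraph{Step 2: the points on the curve.}
Let $Z_0$ be a geometric component of the curve $f=0$ in $U\times\bar U$. If $Z_0$ is not defined over $\Q^\ab$, its $\Q^\ab$-points lie in its intersection with a distinct conjugate. If one of its projections is constant, it contains at most one point $(P,\bar P)$. Otherwise we discard its singular points and pass to its smooth projective model~$Z$, which has positive genus.

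Assume that $Z$ is not balanced. Then the union $\Omega$ of the supports of the divisors $\pi_1^*c_i-\pi_2^*\bar c_i$ is non-empty. So $Z\smallsetminus\Omega$ is an affine curve over $\Q^\ab$, and it contains the normalization of~$Z_0$. Consider the compact set
$$
\mathcal R=\{z\in Z(\C):\pi_2(z)=\overline{\pi_1(z)}\}.
$$
A point $z\in\mathcal R\cap\Omega$ lies above some $(c_i,\bar c_i)$, and the functions $t_i\circ\pi_1$ and $\bar t_i\circ\pi_2$ vanish at $z$ to different orders. Their absolute values then differ on a punctured neighbourhood of $z$, so $z$ is isolated in~$\mathcal R$. It follows that $\mathcal R\smallsetminus\Omega$ is compact, and the affine coordinates of $Z\smallsetminus\Omega$ are bounded on it.

This applies equally to every Galois conjugate. At the points $(P,\bar P)$, with $P\in X(\Q^\ab)$ integral, these coordinates therefore have bounded house and bounded denominator. By Lemma~\ref{L.house}, such points lie in a computable finite set.

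Only the balanced components remain, and Lemma~\ref{L.real} gives both parts of the theorem. \qed

\section{The Classical Modular Curves}\label{S.modular}

Fix a cusp and a local parameter $q$ at it. For a unit $u$ write
$$
u=\mathrm{const}\cdot q^{n(u)}\bigl(1+\kappa(u)q+\cdots\bigr).
$$

\begin{lemm}\label{L.plane}
If $(X,j)$ is real, the vectors $(n(u),\kappa(u))$ lie in a real subspace of $\R\times\C$ of dimension~$2$.
\end{lemm}

\begin{proof}
Let $e=\deg\pi$, and let $u'$ be the norm of $u$ to~$X'$. Comparing divisors, we see that $\pi^*u'$ is a constant multiple of~$u^e$. The divisor of $u'$ is fixed by $\iota$, so a constant multiple of $u'$ is $\iota$-invariant. Take an $\iota$-invariant local parameter $s$ at the image of our cusp, and write $s\circ\pi=t^e$. Then $u=\mathrm{const}\cdot t^{n(u)}(1+\beta t+\cdots)$ with $\beta\in\R$. If $t=\lambda q(1+\mu q+\cdots)$, we obtain $(n(u),\kappa(u))=n(u)(1,\mu)+\beta(0,\lambda)$.
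\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.modular}]
The listed curves have positive genus and at least three cusps, and they and their cusps are defined over $\Q^\ab$. We must show that they are not real. For $X_1(N)$ we can write $N=ab$ with $a,b\geqslant3$. For $X_0(N)$ we have $ab\mid N$ with $a=b\geqslant3$. We use the cusp $\infty$ and $q=e^{2\pi i\tau}$.

The units $\Delta(a\tau)/\Delta(\tau)$ and $\Delta(ab\tau)/\Delta(\tau)$ give the vectors $(a-1,24)$ and $(ab-1,24)$, which span $\R\times\R$. By Lemma~\ref{L.plane}, it suffices to find a unit with $\kappa(u)\notin\R$.

Put $\zeta=e^{2\pi i/b}$. For $0<x<a$ and $y\in\Z$, consider the following power of a Siegel function:
$$
G_{x,y}(\tau)=g_{(x/a,\,y/b)}(a\tau)^{12ab}
=\mathrm{const}\cdot q^{*}\prod_{n\geqslant0}
\bigl((1-\zeta^yq^{an+x})(1-\zeta^{-y}q^{an+a-x})\bigr)^{12ab}.
$$
For $r\in(ab)^{-1}\Z^2\smallsetminus\Z^2$, the function $g_r^{12ab}$ depends only on $r$ modulo $\Z^2$, and $g_r^{12ab}\circ M=g_{rM}^{12ab}$ for $M\in\mathrm{SL}_2(\Z)$; see~\cite[Chapter~2]{KL}. Given $\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)\in\Gamma_0(ab)$, apply this with $M=\left(\begin{smallmatrix}\alpha&a\beta\\\gamma/a&\delta\end{smallmatrix}\right)$. We find that the given matrix takes $G_{x,y}$ to $G_{\alpha x,\delta y}$, the first index being read modulo~$a$.

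Thus $G_{1,1}$ is a unit on $X_1(ab)$, with $\kappa=-12ab\,\zeta$. When $a=b$, the product of the $G_{x,y}$ over the classes with $xy\equiv1\pmod a$ is a unit on $X_0(N)$, with $\kappa=-24a^2\zeta$. Neither number is real.

Finally, if $u$ is a unit on $X_0(N^2)$, then $u(\tau/N)$ is a unit on $X(N)$. So the same three vectors occur for $X(N)$, with the parameter $q^{1/N}$.
\end{proof}

\section{The Relations between Cross-Ratios}\label{S.relations}

Let $H=G\oplus\gen Q$ be a finite subgroup of an elliptic curve in Weierstrass form, where the order of $Q$ is prime to $|G|$. We allow $Q=0$. For non-zero $a,a',b,b'\in G$ with $a,a'\notin\{\pm b,\pm b'\}$, put
\begin{equation}\label{E.rho}
\rho(a,a',b,b')=
\frac{\bigl(x(a)-x(b+Q)\bigr)\bigl(x(a')-x(b'+Q)\bigr)}
     {\bigl(x(a)-x(b'+Q)\bigr)\bigl(x(a')-x(b+Q)\bigr)} .
\end{equation}
These \emph{cross-ratios} are non-zero and do not depend on the Weierstrass equation.

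\begin{prop}\label{P.relations}
There is an effective non-decreasing function $c(m)$ with the following property. Let $A=E_1\times\dots\times E_m$ be a product of complex elliptic curves, and let $\varepsilon_1,\dots,\varepsilon_m\in\{\pm1\}$. Let $H=G\oplus\gen Q$ be a finite subgroup of $A$ on which each projection $\pr_i$ is injective, with $|G|>c(m)$ and the order of $Q$ prime to~$|G|$. Denote by $\rho_i$ the cross-ratio computed in $E_i$, and assume that all the values of $\prod_i\rho_i^{\varepsilon_i}$ are roots of unity.

Then there exist an index $i$ with $\varepsilon_i=-\varepsilon_1$, an isogeny $\phi\colon E_1\to E_i$ and a positive integer $\nu$ such that
$$
\deg\phi\leqslant c(m),\qquad \nu\leqslant c(m),\qquad
\phi\circ\pr_1=\nu\,\pr_i\quad\text{on }H.
$$
If $m=2$, then moreover $E_1\cong E_2$.
\end{prop}

\begin{proof}
Choose $b_0,\dots,b_{m+1}\in G$ such that
\begin{equation}\label{E.generic}
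n!\,(b_k-b_l)\ne0\quad(k\ne l),\qquad n!\,(b_k+b_l)\ne0\quad(\text{all }k,l),
\end{equation}
where $n=n(m)$ will be fixed in Step~3. This is possible when $|G|$ is large, because $n!$ kills at most $(n!)^2$ elements of~$G$. Below, ``bounded'' means bounded effectively in terms of $m$ alone, independently of $n$ and of the~$b_k$. Put $t_k=b_k+Q$ and $x_i=x\circ\pr_i$, and define functions on $A$ by
$$
f_k=\prod_{i=1}^m\bigl(x_i-x_i(t_k)\bigr)^{\varepsilon_i}.
$$

\emph{Step 1: $G$ lies on a divisor of bounded degree.}
Let $G'$ be $G$ with $0$ and the $\pm b_k$ removed. By the hypothesis, there are constants $\gamma_k\ne0$ such that $\gamma_kf_k/f_0$ takes only roots of unity as values on~$G'$, for $1\leqslant k\leqslant m+1$. These are $m+1$ rational functions of bounded degree in the $m$ variables $x_i$. So they satisfy a non-trivial polynomial relation of bounded degree.

Evaluate this relation at $a\in G'$ and take a minimal vanishing subsum. By Evertse~\cite{Ev}, for non-zero complex $\alpha_1,\dots,\alpha_s$ the equation $\alpha_1\zeta_1+\dots+\alpha_s\zeta_s=1$ has at most $(s+1)^{3(s+1)^2}$ solutions in roots of unity with no vanishing subsum. Hence the quotient of two monomials in our subsum belongs to a set of bounded size, independent of~$a$. In other words, every $a\in G'$ satisfies one of a bounded number of equations
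\begin{equation}\label{E.monomial}
\prod_{k=0}^{m+1}f_k^{e_k}=\beta,
\end{equation}
where $\beta\in\C^\times$ and the integers $e_k$ are bounded, not all zero, and of sum zero. None of these equations holds identically on $A$, by~\eqref{E.generic}.

Let $\mathcal L=\bigotimes_i\pr_i^*\mathcal O(3[0])$. Clearing denominators, we find that $G$ lies on the support $V$ of a divisor in $|\mathcal L^\delta|$, with $\delta$ bounded. Each component of $V$ either is a fibre of some $\pr_i$ or satisfies an equation~\eqref{E.monomial}.

\emph{Step 2: an algebraic subgroup.}
We use the standard argument from the theory of zero estimates (compare~\cite{MW}). Put
$$
W=\bigcap_{a\in G}(V-a),\qquad B=\{z\in A:z+W\subset W\}=\bigcap_{w\in W}(W-w).
$$
The set $B$ is a closed submonoid of $A$, hence a subgroup. It contains $G$, and $B\subset V$ because $0\in W$. Every translate of $V$ is the common zero set of some sections of $\mathcal L^{\delta+1}$, since the translates of $\mathcal L$ have no base points. The same is then true of~$B$. By B\'ezout's inequality, the degree of the identity component $B^0$ and the index $[B:B^0]$ are bounded.

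As $|G|$ is large, $G\cap B^0\ne0$. So each projection $\varpi_i=\pr_i|_{B^0}\colon B^0\to E_i$ is surjective. Therefore an equation~\eqref{E.monomial} holds identically on~$B^0$. Taking divisors and using $\sum e_l=0$, we obtain
\begin{equation}\label{E.divisor}
\sum_{i,l}\varepsilon_ie_l\,\varpi_i^*\bigl([\pr_it_l]+[-\pr_it_l]\bigr)=0 .
\end{equation}
The fibres of the $\varpi_i$ are reduced.

\emph{Step 3: cancellation.}
Fix $k$ with $e_k\ne0$, and a component $Y$ of $\varpi_1^{-1}(\pr_1t_k)$. Suppose that $Y$ is also a component of $\varpi_i^{-1}(\pm\pr_it_l)$. Then $\ker\varpi_1$ and $\ker\varpi_i$ have the same identity component. So the image of $B^0$ in $E_1\times E_i$ is an elliptic curve $D$, and it contains $(\pr_1t_k,\pm\pr_it_l)$. The degrees of $D\to E_1$ and $D\to E_i$ are at most the numbers of components of these kernels, hence are bounded.

Let $\phi\colon E_1\to E_i$ be $[B:B^0]$ times the composite of the dual of $D\to E_1$ with $D\to E_i$. Put $\nu=[B:B^0]\deg(D\to E_1)$. Then $\deg\phi$ and $\nu$ are bounded, and
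\begin{equation}\label{E.match}
\phi\circ\pr_1=\nu\,\pr_i\quad\text{on }G,\qquad
\phi(\pr_1t_k)=\pm\nu\,\pr_it_l .
\end{equation}
We take for $n$ the bound for~$\nu$. Multiply the second equation by an integer that is $1$ modulo $|G|$ and kills~$Q$, and compare with the first. This gives $\nu(b_k\mp b_l)=0$. By~\eqref{E.generic}, we have $l=k$ and the sign in~\eqref{E.match} is~$+$. Hence $\phi\circ\pr_1=\nu\,\pr_i$ on all of~$H$.

The coefficient of $Y$ in~\eqref{E.divisor} is thus $e_k\sum\varepsilon_i$, the sum being over those $i$ with $Y\subset\varpi_i^{-1}(\pr_it_k)$. It vanishes, so one such $i$ has $\varepsilon_i=-\varepsilon_1$. This proves the main assertion.

If $m=2$, we have shown that $\varpi_1^{-1}(\pr_1t_k)\subset\varpi_2^{-1}(\pr_2t_k)$, and the opposite inclusion follows by symmetry. So $\varpi_1$ and $\varpi_2$ have the same kernel. It is trivial, because $B^0\subset E_1\times E_2$. Hence $E_1\cong B^0\cong E_2$.
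\end{proof}

\section{The Torsion}\label{S.torsion}

Let $K$, $S$, $L$, $d$ and $E$ be as in Theorem~\ref{T.torsion}. Note that $L$ contains all roots of unity, and that every curve isogenous to $E$ has $S$-integral $j$-invariant. We put $c=c\bigl(2^{|S|+[K:\Q]}d\bigr)$. The constants $C_1$ and $C_2$ below are effective and depend only on $K$, $S$ and~$d$.

\subsection{Lemmas}
Let $H=G\oplus\gen Q\subset E(L)$ be as in Section~\ref{S.relations}.

\begin{lemm}\label{L.units}
The cross-ratios~\eqref{E.rho} are units at every place that is not above $S$ and does not divide~$|H|$. If $|G|$ is prime, they are $S$-units.
\end{lemm}

\begin{proof}
Let $w$ be a place of $\bar\Q$ not above~$S$. Choose a Weierstrass equation over $\bar\Q$ with good reduction at $w$, and put $\lambda(R)=\frac12\log\max(1,|x(R)|_w)$. The quasi-parallelogram law for the N\'eron function \cite[Chapter~VI, Theorem~4.1 and Exercise~6.3]{Si} reads
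$$
\log|x(R)-x(R')|_w=2\lambda(R)+2\lambda(R')-\lambda(R+R')-\lambda(R-R').
$$
Hence $\log|\rho|_w$ is a sum of eight terms of the type $\lambda(a\pm b\pm Q)$, four with each sign. In each of them $a\pm b\ne0$.

For a non-zero torsion point $R$, we have $\lambda(R)=0$ unless the order of $R$ is a power of the residue characteristic. This proves the first assertion, and also the second when $Q\ne0$. If $Q=0$ and $|G|$ is prime, then $\lambda$ is constant on $G\smallsetminus\{0\}$, because $\lambda(nR)\geqslant\lambda(R)$. So the eight terms cancel.
\end{proof}

Let $T\supset S$ be a set of at most $|S|+[K:\Q]$ places of~$K$. As $K^\ab/K$ is abelian, all the places above $v\in T$ have the same decomposition group. Choose an element $\sigma_v$ in it, and for $J\subset T$ put $\sigma_J=\prod_{v\in J}\sigma_v$. Consider the couples $(J,\tau)$, where $\tau\colon L\to\bar\Q$ extends~$\sigma_J$. There are $2^{|T|}d$ of them. We call a couple \emph{odd} if $|J|$ is odd.

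\begin{lemm}\label{L.conjugate}
Assume that $|G|>c$ and that the cross-ratios are $T$-units. Then there exist an odd couple $(J,\tau)$, an isogeny $\phi\colon E\to E^\tau$ and a positive integer $\nu$, with $\deg\phi\leqslant c$ and $\nu\leqslant c$, such that $\phi(R)=\nu R^\tau$ for all $R\in H$.
\end{lemm}

\begin{proof}
Let $u\in K^\ab$ be a $T$-unit. For $v\in T$ and any non-zero $y\in K^\ab$, the quotient $y/\sigma_v(y)$ has absolute value $1$ at all the places above~$v$. Since the $\sigma_v$ commute, $\prod_J\sigma_J(u)^{(-1)^{|J|}}$ has absolute value $1$ at every place. By Kronecker's theorem it is a root of unity.

Taking for $u$ the norm of a cross-ratio $\rho$ from $L$ to $K^\ab$, we see that $\prod_{(J,\tau)}\tau(\rho)^{(-1)^{|J|}}$ is a root of unity. Now apply Proposition~\ref{P.relations} to $\prod_{(J,\tau)}E^\tau$, with $H$ embedded by $R\mapsto(R^\tau)$ and with $(\varnothing,\mathrm{id})$ as the first index.
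\end{proof}

We now specify the $\sigma_v$. Given a prime $p$, we make each $\sigma_v$ act on $\mu_{p^\infty}$ as the $n_v$-th power map, for an integer~$n_v$. Fix a multiple $k$ of $[K:\Q]!$ with $2^k>c$.
\begin{itemize}
\item If $v$ is infinite, and hence real, take the complex conjugation. Then $n_v=-1$.
\item If $v$ is finite and $v\nmid p$, take the $k$-th power of a Frobenius element. Then $n_v=(\mathrm Nv)^k$.
\item If $v\mid p$, the image of the decomposition group in $\Z_p^\times$ has index at most $[K:\Q]$. So we can arrange $n_v=2^k$ if $p$ is odd, and $n_v=3^k$ if $p=2$.
\end{itemize}
The first two choices do not depend on~$p$. For odd $|J|$, the integer $n_J=\prod_{v\in J}n_v$ either equals $-1$ or exceeds $c$ in absolute value. So, with $\phi$, $\nu$ and $J$ as in Lemma~\ref{L.conjugate}, and provided that $T\smallsetminus S$ contains only places above~$p$, we have
\begin{equation}\label{E.nonzero}
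0<|\deg\phi-\nu^2n_J|\leqslant C_1 .
\end{equation}
We may assume that $C_1\geqslant c$.

\subsection{The Prime Power Levels}

\begin{prop}\label{P.power}
Let $q$ be a power of a prime~$p$. If $E(L)$ contains $E[q]$ or a point of order $q^2$, then $q\leqslant C_1$.
\end{prop}

\begin{proof}
Let $P\in E(L)$ have order $q^2$. The $q$-torsion of $E/\gen{qP}$ is generated by the images of $P$ and of $E[q]$. The latter image is isomorphic to $\mu_q$, so all this $q$-torsion is $L$-rational. We may therefore assume that $E[q]\subset E(L)$, and also that $q>c$.

Apply Lemmas~\ref{L.units} and~\ref{L.conjugate} with $G=E[q]$, $Q=0$ and $T=S\cup\{v\mid p\}$. For a basis $P,R$ of $E[q]$, the Weil pairing satisfies
$$
e_q(P,R)^{\deg\phi}=e_q(\phi P,\phi R)=e_q(\nu P^\tau,\nu R^\tau)=e_q(P,R)^{\nu^2n_J}.
$$
So $q$ divides $\deg\phi-\nu^2n_J$, and we conclude by~\eqref{E.nonzero}.
\end{proof}

\subsection{The Mixed Levels}
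Let $C_2$ exceed $C_1$, $4c^3$ and the residue characteristics of the finite places in~$S$.

\begin{prop}\label{P.mixed}
Assume that $E(L)$ contains points $P_0,\dots,P_{r-1}$ of distinct prime orders $p_0,\dots,p_{r-1}$, all greater than~$C_2$. Then $r\leqslant|S|+\log_2d$.
\end{prop}

\begin{proof}
We may assume that $r\geqslant2$. We take $T=S$, so that the $\sigma_v$ and the $n_v$ are the same for all the~$p_i$. Complete each $P_i$ to a basis $P_i,R_i$ of $E[p_i]$.

For $I\subset\{1,\dots,r-1\}$, let $\psi_I\colon E\to E_I$ be the quotient by the group generated by the $P_i$ with $i\in I$. For $i\in I$ the point $\psi_I(R_i)$ is $L$-rational, because $E[p_i]/\gen{P_i}\cong\mu_{p_i}$. Apply Lemmas~\ref{L.units} and~\ref{L.conjugate} to $E_I$, with
$$
G=\gen{\psi_I(P_0)},\qquad
Q=\sum_{i\in I}\psi_I(R_i)+\sum_{i\notin I,\ i\ne0}\psi_I(P_i).
$$
We obtain an odd couple $(J,\tau)$, an integer $\nu_I$ and an isogeny $\phi\colon E_I\to E_I^\tau$. Extend $\tau$ to~$\bar\Q$.

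The kernel of the dual isogeny $\hat\psi_I$ is generated by the $\psi_I(R_i)$ with $i\in I$, so $\phi$ maps it into the kernel of~$\hat\psi_I^\tau$. Hence there is an isogeny $\phi_I\colon E\to E^\tau$, of the same degree as $\phi$, with $\phi_I\hat\psi_I=\hat\psi_I^\tau\phi$. It follows that $\psi_I^\tau\phi_I=\phi\psi_I$, and therefore
\begin{equation}\label{E.descend}
\phi_I(P_i)=\nu_IP_i^\tau\quad(i\notin I),\qquad
\phi_I(R_i)\in\nu_IR_i^\tau+\gen{P_i^\tau}\quad(i\in I).
\end{equation}

Suppose that two distinct sets $I$ and $I'$ give the same couple $(J,\tau)$. We may assume that there is an $i\in I\smallsetminus I'$. The homomorphism $\nu_{I'}\phi_I-\nu_I\phi_{I'}$ kills $P_0$ and has degree at most $4c^3<p_0$, so it is zero. As $\nu_{I'}$ is invertible modulo $p_i$, equation~\eqref{E.descend} for $I'$ gives $\phi_I(P_i)=\nu_IP_i^\tau$. Combining this with~\eqref{E.descend} for $I$ and taking the Weil pairing of $P_i$ and $R_i$, we find
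$$
\deg\phi_I\equiv\nu_I^2n_J\pmod{p_i}.
$$
This contradicts~\eqref{E.nonzero}.

Thus the $2^{r-1}$ sets $I$ give distinct odd couples. There are only $2^{|S|-1}d$ odd couples, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.torsion}]
By Proposition~\ref{P.power}, the $p$-primary part of $E(L)_{\mathrm{tors}}$ has effectively bounded order for $p\leqslant C_2$, and has order $1$ or $p$ for $p>C_2$. Proposition~\ref{P.mixed} bounds the number of primes $p>C_2$ that occur.
\end{proof}

\subsection{The Prime Levels}

\begin{proof}[Proof of Theorem~\ref{T.nonreal}]
By Theorem~\ref{T.torsion}, with $K=\Q$, $S=\{\infty\}$ and $d=1$, it suffices to exclude a subgroup $G\subset E(\Q^\ab)$ of prime order $p>c(2)$. Take $Q=0$. By Lemma~\ref{L.units} the cross-ratios $\rho$ are units of $\Q^\ab$, so the quotients $\rho/\bar\rho$ are roots of unity. The last assertion of Proposition~\ref{P.relations}, applied to $E\times\bar E$, gives $E\cong\bar E$. Hence $j(E)$ is real, contrary to the hypothesis.
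\end{proof}

{\footnotesize
\begin{thebibliography}{99}
\bibitem{AS} I.~Aliev, C.~Smyth, Solving algebraic equations in roots of unity, \emph{Forum Math.} 24 (2012).
\bibitem{Bi} Yu.~Bilu, Effective analysis of integral points on algebraic curves, \emph{Israel J. Math.} 90 (1995).
\bibitem{BI} Yu.~Bilu, M.~Illengo, Effective Siegel's theorem for modular curves, arXiv:0905.0418.
\bibitem{Ch} M.~Chou, Torsion of rational elliptic curves over the maximal abelian extension of $\Q$, \emph{Pacific J. Math.} 302 (2019).
\bibitem{DZ} R.~Dvornicich, U.~Zannier, Cyclotomic Diophantine problems, \emph{Duke Math. J.} 139 (2007).
\bibitem{Ev} J.-H.~Evertse, The number of solutions of linear equations in roots of unity, \emph{Acta Arith.} 89 (1999).
\bibitem{GL} E.~Gonz\'alez-Jim\'enez, \'A.~Lozano-Robledo, Elliptic curves with abelian division fields, \emph{Math. Z.} 283 (2016).
\bibitem{HS} M.~Hindry, J.~H.~Silverman, Sur le nombre de points de torsion rationnels sur une courbe elliptique, \emph{C.~R. Acad. Sci. Paris} 329 (1999).
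\bibitem{Ka} K.~Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, \emph{Ast\'erisque} 295 (2004).
\bibitem{KL} D.~Kubert, S.~Lang, \emph{Modular Units}, Springer, 1981.
\bibitem{La} M.~Laurent, \'Equations diophantiennes exponentielles, \emph{Invent. Math.} 78 (1984).
\bibitem{Le} A.~Levin, Variations on a theme of Runge, \emph{J. Th\'eor. Nombres Bordeaux} 20 (2008).
\bibitem{Lo} J.~H.~Loxton, On the maximum modulus of cyclotomic integers, \emph{Acta Arith.} 22 (1972).
\bibitem{MW} D.~Masser, G.~W\"ustholz, Zero estimates on group varieties I, \emph{Invent. Math.} 64 (1981).
\bibitem{Me} J.~B.~Mello, On effective integral points in abelian varieties minus several ample divisors, arXiv:2612.40668.
\bibitem{Ri} K.~Ribet, Torsion points of abelian varieties in cyclotomic extensions, \emph{Enseign. Math.} 27 (1981).
\bibitem{SV} S.~Siksek, R.~Visser, Curves with few bad primes over cyclotomic $\Z_\ell$-extensions, \emph{Algebra Number Theory} 19 (2025).
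\bibitem{Si} J.~H.~Silverman, \emph{Advanced Topics in the Arithmetic of Elliptic Curves}, Springer, 1994.
\bibitem{Tu} G.~C.~Turcas, On Serre's uniformity question and the Bombieri--Lang conjecture, arXiv:2612.13015.
\end{thebibliography}}

\end{document}
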